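\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\sk}{\mathsf k}
\newcommand{\dd}{\,\mathrm d}
\newcommand\norm[1]{\lVert #1 \rVert}
\newcommand\inner[1]{\langle #1 \rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{The exact exchange-correlation kernel of the dense electron gas and the error of the adiabatic approximation}
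\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dyson equation of linear response time-dependent density functional theory is exact for an unknown, frequency-dependent kernel, which in practice is replaced by an adiabatic one. We determine the exact kernel to leading order for the three-dimensional electron gas at high density. We start from the many-body Hamiltonian with Coulomb interaction and take the thermodynamic limit first. The orientation-averaged response function is given by the Dyson equation with the frequency-dependent exchange kernel, up to an error $O(r_s^2\log^2 r_s)$, where $r_s$ is the Wigner-Seitz radius. It follows that the random phase approximation, the adiabatic local density approximation and even the best adiabatic kernel all have errors of exact order $r_s$, with explicit constants. We also prove that double excitations carry a spectral weight of at least $cr_s^2$ in every region above the particle-hole continuum, so that the remainder is sharp up to the logarithm. Finally, we show that there is no density, high or low, at which the exact kernel is adiabatic.
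\end{abstract}

\tableofcontents

\section{Introduction}

Excitation spectra of large electronic systems are usually computed with linear response time-dependent density functional theory (LR-TDDFT). The method relates the density-density response function (DDRF) $\chi$ of the interacting system to the DDRF $\chi_0$ of the Kohn-Sham system through the Dyson equation
\begin{align}\label{eq:dyson}
\chi(z)=\chi_0(z)+\chi_0(z)F(z)\chi(z),
\end{align}
where $z$ is the complex frequency. The exact Hartree plus exchange-correlation kernel is $F=\chi_0^{-1}-\chi^{-1}$, and it is unknown. Most calculations replace it by an \emph{adiabatic} kernel, that is, one which does not depend on $z$. The standard choices are the random phase approximation (RPA) and the adiabatic local density approximation (ALDA).

The approximate equations are by now well understood. The RPA Dyson equation was analyzed in \cite{CDF}. Carvalho Corso \cite{Corso} solved it for general bounded adiabatic kernels in terms of a Casida operator, and showed that the usual kernels leave the continuous spectrum of the Kohn-Sham response in place. Stability and resonances were studied in \cite{DLL}. On the side of the exact theory, existence and uniqueness of the time-dependent Kohn-Sham potential on the torus were recently proved for short times \cite{LLO1,LLO2}. None of these works compares the solution of an approximate Dyson equation with the many-body response. The accuracy of the approximate spectra is named as an important open problem in \cite{Corso}.

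We study this problem for the uniform electron gas. The ALDA and its frequency-dependent refinements \cite{GK} are built from this system, and its Kohn-Sham system is the free Fermi gas. Formal perturbation theory predicts the leading term of its kernel at high density \cite{DuBois,HAS}, as well as an absorption by double excitations at the next order \cite{GL}; see \cite{GV} for a survey. The gas is infinite and gapless and its interaction has long range, so these expansions are not covered by regular perturbation theory. Rigorous work has concentrated on the energy. In the thermodynamic limit, the exchange energy was derived by Graf and Solovej \cite{GS}, following Bach \cite{Bach}, and an RPA upper bound on the correlation energy of a weakly interacting gas was obtained in \cite{BLPS}. On a fixed torus in the mean-field scaling, the RPA is known to describe the correlation energy and the bosonic excitations \cite{BNPSS,CHN1,CHN2}, and the momentum distribution has been computed for trial states \cite{BLN}. To our knowledge, there is no earlier derivation of the exchange-correlation part of the kernel from the many-body Hamiltonian.

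Our results concern true ground states in the thermodynamic limit, and are the following.
\begin{enumerate}[label=(\arabic*)]
\item We expand the exact DDRF to first order in $r_s$, with a remainder $O(r_s^2\log^2r_s)$. This identifies the exact exchange-correlation kernel at high density as the frequency-dependent exchange kernel.
\item We compute the leading error of the RPA, of the ALDA, and of the best possible adiabatic kernel. Each is of exact order $r_s$.
\item We prove two-sided bounds on the absorption by double excitations, whose absence is a well-known defect of adiabatic approximations \cite{MZCB}.
\item We prove, with no smallness assumption, that the exact kernel is not adiabatic at any density.
\end{enumerate}

The proof of (1) does not construct the ground state or the dynamics. We use the equation of motion for retarded correlation functions \cite{Zubarev} on both sides, so that the error is quadratic in a residual. At a given wave vector, the residual is a sum over the whole gas and we cannot bound it. After averaging over wave vectors, however, it becomes a local operator, and second moments of the electric field suffice. The remaining terms are ground state expectations of commutators. We control them by the kinetic energy needed to excite two particles, an idea that goes back to \cite{HPR} in the mean-field setting.

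\section{Main results}

\subsection{The response function of the electron gas}

Let $V=L^3$, let momenta range over $(2\pi/L)\mathbb Z^3$, and let $\theta$ be the indicator function of the closed unit ball. We put $N=2\sum_p\theta(p)$ electrons with spin $\frac12$ on the torus of side $L$, with Hamiltonian
\begin{align*}
H=T+\lambda W,\qquad T=-\frac12\sum_{j}\Delta_j,\qquad W=\frac1V\sum_{i<j}\sum_{k\neq0}v(k)e^{ik\cdot(x_i-x_j)},\qquad v(k)=\frac{4\pi}{|k|^2}.
\end{align*}
This is the electron gas with a neutralizing background, with lengths in units of $k_F^{-1}$ and energies in units of $k_F^2$, where $k_F$ is the Fermi momentum in atomic units. The coupling constant is $\lambda=k_F^{-1}=(4/9\pi)^{1/3}r_s$.

Let $\Psi$ be any normalized ground state with a definite total momentum, let $E_0$ be its energy, and set $K=H-E_0$ and $\rho_q=\sum_je^{iq\cdot x_j}$. The absorption spectrum is the positive measure $\nu_L$ on $[0,\infty)^2$ given by
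\begin{align*}
\int g\dd\nu_L=\frac{(2\pi)^3}{V^2}\sum_{q\neq0}\inner{\rho_q\Psi,\,2K\,g(|q|,K)\,\rho_q\Psi}.
\end{align*}
The $f$-sum rule states that $\inner{\rho_q\Psi,K\rho_q\Psi}+\inner{\rho_{-q}\Psi,K\rho_{-q}\Psi}=N|q|^2$. Hence every sequence $L\to\infty$ has a subsequence along which $\nu_L$ converges vaguely, and the limit $\nu$ has the form
\begin{align*}
\int g\dd\nu=\int_{\R^3}\int_{[0,\infty)}g(|q|,\omega)\,\nu_q(\mathrm d\omega)\dd q,\qquad \nu_q([0,\infty))\leq\frac{|q|^2}{3\pi^2},
\end{align*}
where $\nu_q$ depends only on $|q|$.

\begin{definition*}[Thermodynamic response] A thermodynamic response at coupling $\lambda$ is a function
\begin{align*}
\chi(q,z)=\int\frac{\nu_q(\mathrm d\omega)}{z^2-\omega^2},\qquad \im z>0,
\end{align*}
where $\nu$ is any limit as above, for any choice of ground states.
\end{definition*}

Thus $\chi$ is the Fourier transform of the DDRF in space and time, averaged over the direction of $q$. The Dyson equation \eqref{eq:dyson} is a scalar equation for each $q$. All constants below are independent of the choices made in this definition.

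\subsection{The exact kernel at high density}

For given $q\neq0$ and $z$, put
\begin{align*}
\Delta_p=p\cdot q+\tfrac12|q|^2,\qquad D_p=\theta(p)-\theta(p+q),\qquad u_p=(z-\Delta_p)^{-1}.
\end{align*}
The Kohn-Sham response (the Lindhard function) and the first-order exchange response \cite{HAS} are
\begin{align}\label{eq:chi0chix}
\chi_0(q,z)=2\int D_pu_p\frac{\mathrm dp}{(2\pi)^3},\qquad
\chi_{\rm x}(q,z)=\iint v(p-p')D_pD_{p'}(u_p-u_{p'})^2\frac{\mathrm dp\dd p'}{(2\pi)^6}.
\end{align}
Both are holomorphic outside $[-\omega_+,\omega_+]$, where $\omega_+(q)=|q|+|q|^2/2$ is the upper edge of the particle-hole continuum. For $\im z>0$ we have $\chi_0\neq0$, and we define the \emph{exchange kernel} $f_{\rm x}=\chi_{\rm x}/\chi_0^2$.

\begin{theorem}[Exact response at high density]\label{thm:main}
There is an integer $m$, and for each $R\geq1$ a constant $C_R$, such that the following holds. For $0<\lambda\leq\frac12$, every thermodynamic response $\chi$, and all $z$ with $|z|\leq R$ and $\im z>0$,
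\begin{align}\label{eq:main}
\int_{|q|\leq R}\Bigl|\chi-\chi_0-\lambda\,\chi_0^2\,(v+f_{\rm x})\Bigr|(q,z)\dd q\leq \frac{C_R}{(\im z)^{m}}\,\lambda^2\log^2\lambda .
\end{align}
In particular, for each $z$ the exact kernel $F=\chi_0^{-1}-\chi^{-1}$ satisfies
\begin{align*}
\lambda^{-1}F(\cdot,z)-v\longrightarrow f_{\rm x}(\cdot,z)\quad\mbox{in measure on bounded sets, as }\lambda\to0.
\end{align*}
\end{theorem}

\begin{remark*}[Orientation average] We cannot exclude that the ground state deforms the Fermi surface by an amount of order $\lambda$. The average over the direction of $q$ removes the first-order effect of such a deformation, and this is its only role.
\end{remark*}

\begin{remark*}[Range of validity] Since \eqref{eq:main} is polynomial in $1/\im z$, it controls smooth windows of real frequencies, and it remains informative when $q$ and $z$ are small powers of $\lambda$. It does not reach the plasmon scale $|q|\sim\sqrt\lambda$, nor the static limit at fixed $\lambda$.
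\end{remark*}

\subsection{Accuracy of adiabatic approximations}

In our units the RPA kernel is $\lambda v$. The ALDA kernel is $\lambda(v-\pi)+o(\lambda)$, where the $o(\lambda)$ is the correlation part. The next proposition compares the constant $-\pi$ with $f_{\rm x}$. The two limiting values in it are familiar from the compressibility and third-moment sum rules \cite{GK,GV}.

\begin{proposition}[Frequency dependence of $f_{\rm x}$]\label{prop:fx}
For every $q\neq0$, the function $f_{\rm x}(q,\cdot)$ is not constant. For $\im s>0$ the limit $\mathfrak f(s)=\lim_{q\to0}f_{\rm x}(q,|q|s)$ exists, and
\begin{align*}
\lim_{\eta\to0^+}\mathfrak f(i\eta)=-\pi,\qquad\lim_{\eta\to\infty}\mathfrak f(i\eta)=-\frac{3\pi}5.
\end{align*}
\end{proposition}

Theorem~\ref{thm:main} therefore derives the ALDA from the Schr\"odinger equation in the iterated limit of high density, long wavelength and $|z|\ll|q|$. At long wavelength with $|z|\gg|q|$, the ALDA overestimates the exchange-correlation kernel by the factor $5/3$.

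To measure the error, fix a shell $\mathcal Q=\{R^{-1}\leq|q|\leq R\}$ with $R>1$, and a compact line segment $I$ of positive length in the open upper half-plane. For a kernel $F$, set
\begin{align*}
\chi_F=\frac{\chi_0}{1-F\chi_0},\qquad\operatorname{Err}(F)=\int_{\mathcal Q}\int_I|\chi-\chi_F|\,|\mathrm dz|\dd q .
\end{align*}

\begin{corollary}[Sharp error of adiabatic kernels]\label{cor:error} As $\lambda\to0$:
\begin{enumerate}[label=(\roman*)]
\item If $F=\lambda(v+f)+o(\lambda)$ uniformly on $\mathcal Q$, with $f=f(q)$ bounded, then
\begin{align*}
\lambda^{-1}\operatorname{Err}(F)\to\int_{\mathcal Q}\int_I|\chi_0|^2|f_{\rm x}-f|\,|\mathrm dz|\dd q.
\end{align*}
This covers the RPA ($f=0$) and the ALDA ($f=-\pi$).
\item With the infimum taken over all real measurable functions $F(q)$,
\begin{align*}
\lambda^{-1}\inf_F\operatorname{Err}(F)\to\int_{\mathcal Q}\min_{f\in\R}\int_I|\chi_0|^2|f_{\rm x}-f|\,|\mathrm dz|\dd q>0 .
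\end{align*}
\item The non-adiabatic kernel $F=\lambda(v+f_{\rm x})$ has $\operatorname{Err}(F)=O(\lambda^2\log^2\lambda)$.
\end{enumerate}
\end{corollary}

\subsection{Absorption above the particle-hole continuum}

For an adiabatic kernel, $\chi_F(q,\cdot)$ is meromorphic on $(\omega_+,\infty)$. It has at most one pole there, because $\chi_0(q,\cdot)$ is strictly decreasing on this interval. This is the translation-invariant form of the invariance of the continuous spectrum in \cite{Corso}. The exact spectrum is different.

\begin{theorem}[Double excitations]\label{thm:doubles}
Let $U$ be a non-empty open set with compact closure in $\{(\kappa,\omega):\kappa>0,\ \omega>\kappa+\kappa^2/2\}$. There are $c_U,C_U>0$ such that, for all sufficiently small $\lambda$,
\begin{align*}
c_U\lambda^2\leq\nu(U)\leq C_U\lambda^2\log^2\lambda .
\end{align*}
\end{theorem}

For small $\lambda$, the RPA, the ALDA and the exchange kernel all give no absorption in $U$. The proof also shows that \eqref{eq:main} would be false with $o(\lambda^2)$ in place of $\lambda^2\log^2\lambda$.

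Our last result holds at all densities.

\begin{theorem}[The exact kernel is never adiabatic]\label{thm:never}
Let $\lambda>0$ be arbitrary and let $\chi$ be a thermodynamic response. There is no function $F(q)$ such that $\chi=\chi_0+\chi_0F\chi$ for almost every $q$ and all $z$ with $\im z>0$.
\end{theorem}

\textit{Outline of the paper.} Section~\ref{sec:background} collects the algebraic tools. In Section~\ref{sec:proofs} we first estimate the ground state and the commutators with the interaction, and then prove the results in the order stated.

\subsection*{Notation}

We write $A\lesssim B$ if $|A|\leq CB$, where $C$ does not depend on $L$, $\lambda$ or $\Psi$. It may depend on $R$ and on fixed cutoff functions. The letter $m$ denotes a large fixed integer, which may increase from line to line, and $\ell=|\log\lambda|$. The Slater determinant filling the unit ball is $\Psi_0$. Expectations in $\Psi$ and $\Psi_0$ are written $\inner{\cdot}$ and $\inner{\cdot}_0$, and a subscript or superscript $0$ on a quantity defined from $\Psi$ means that $\Psi$ is replaced by $\Psi_0$. Inner products are antilinear in the first argument. We set $S_k=V^{-1}\norm{\rho_k\Psi}^2=S_{-k}$. Counting lattice points gives $S_k^0\lesssim|k|$ for $k\neq0$.

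\section{Mathematical background}\label{sec:background}

\subsection{Second quantization}

Let $a_p^*$ and $a_p$ be the creation and annihilation operators of plane waves, and let $a^\#$ stand for either. Their spin labels are suppressed; they are summed over in one-body operators and in sums of occupation numbers $n_p=\inner{a_p^*a_p}$. For a function $\xi$ on the momentum lattice, put
\begin{align*}
a^*(\xi)=V^{-\frac12}\sum_p\xi(p)a_p^*,\qquad\norm{\xi}_2^2=V^{-1}\sum_p|\xi(p)|^2,\qquad|\xi|_*=\norm{\xi}_2+\norm{\xi}_\infty,
\end{align*}
and $a(\xi)=a^*(\xi)^*$. Then $\norm{a^\#(\xi)}=\norm{\xi}_2$. We identify $\xi$ with the function $V^{-1}\sum_p\xi(p)e^{ip\cdot x}$ on the torus, whose $L^1$ and $L^2$ norms together bound $|\xi|_*$. Its translate by $y$ is $\xi^y(p)=\xi(p)e^{-ip\cdot y}$. The field operator $a_y=a(1^y)$ corresponds to a function that is bounded but not square summable.

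The one-body operator with \emph{transfer} $q$ and \emph{symbol} $\alpha$ is
\begin{align*}
\rho_q[\alpha]=\sum_p\alpha(p)a_{p+q}^*a_p .
\end{align*}
Thus $\rho_q[1]=\rho_q$, $[W,\rho_q]=0$ and $[T,\rho_q[\alpha]]=\rho_q[\Delta\alpha]$. If $\alpha,\zeta\in C_c^\infty$, $\zeta=1$ on $\supp\alpha$ and $\tilde\alpha=\alpha(\cdot-q)$, then
\begin{align}\label{eq:rankone}
\rho_q[\alpha]=\int e^{iq\cdot x}\,a^*(\tilde\alpha^x)a(\zeta^x)\dd x,
\end{align}
where the integral is over the torus.

A \emph{local polynomial} of degree $r$ is an operator
\begin{align*}
O=V^{-r}\sum\sk(p_1,\dots,p_r,p_1',\dots,p_r')\,a_{p_1}^*\cdots a_{p_r}^*a_{p_r'}\cdots a_{p_1'},\qquad\sk\in C_c^\infty(\R^{6r}).
\end{align*}
By Fourier inversion of $\sk$, it is an absolutely convergent integral of products of operators $a^\#(\zeta^y)$ with $\zeta\in C_c^\infty$. Hence $\norm O\lesssim\norm{\sk}_{C^m}$, with a constant that depends only on $r$ and on the diameter of $\supp\sk$. Write $O=V^{-1}\sum_qO_q$, where $O_q$ changes the total momentum by $q$. Since $\Psi$ has a definite momentum,
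\begin{align}\label{eq:parseval}
\norm{O\Psi}^2=V^{-2}\sum_q\norm{O_q\Psi}^2,\qquad\norm{[W,O]\Psi}^2=V^{-2}\sum_q\norm{[W,O_q]\Psi}^2 .
\end{align}

\subsection{Splitting of the Coulomb potential}

Fix a radial Schwartz function $\Phi\geq0$ with integral one, such that $\widehat\Phi\geq0$ has compact support. (Take $\widehat\Phi$ to be the convolution square of a non-negative radial bump.) By a dilation we can make $\widehat\Phi$ positive on any given ball, or supported in any given ball around the origin. Let $v^{\rm l}=v\widehat\Phi$, and let $w$ be the periodization of $|x|^{-1}-\Phi*|x|^{-1}$. By Newton's theorem, the latter function is non-negative and decays rapidly. Up to a function of the particle number, which is $O(V)$,
\begin{align*}
W=W^{\rm l}+W^{\rm s},\qquad W^{\rm l}=\frac1{2V}\sum_{k\neq0}v^{\rm l}(k)\rho_k^*\rho_k,\qquad W^{\rm s}=\sum_{i<j}w(x_i-x_j).
\end{align*}
Let $w_y\xi$ be the product of $w(\cdot-y)$ and $\xi$ in position space. Since $w$ is square integrable and both factors decay rapidly,
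\begin{align}\label{eq:wsum}
\int|w_y\zeta^x|_*\dd y\lesssim\norm{\zeta}_{C^m}\qquad(\zeta\in C_c^\infty).
\end{align}
We also record that
\begin{align}\label{eq:Wsa}
[W^{\rm s},a^*(\xi)]=-\int a_y^*\,a^*(w_y\xi)\,a_y\dd y .
\end{align}

\subsection{Retarded correlation functions}

For operators $X,Y$ that preserve the particle number, let $\cL X=[H,X]$ and
\begin{align*}
(X,Y)&=V^{-1}\inner{[X^*,Y]},\\
G(X,Y)&=V^{-1}\inner{X\Psi,(z-K)^{-1}Y\Psi}-V^{-1}\inner{Y^*\Psi,(z+K)^{-1}X^*\Psi}.
\end{align*}
Since $(\cL X)\Psi=KX\Psi$ and $(\cL X)^*\Psi=-KX^*\Psi$, we have the equations of motion
\begin{align}\label{eq:eom}
G\bigl(X,(z-\cL)Y\bigr)=G\bigl((\bar z-\cL)X,Y\bigr)=(X,Y).
\end{align}
We use two seminorms,
\begin{align*}
\norm X_{(0)}^2&=V^{-1}\bigl(\norm{X\Psi}^2+\norm{X^*\Psi}^2\bigr),\\
\norm X_{(1)}^2&=V^{-1}\bigl(\norm{K^{\frac12}X\Psi}^2+\norm{K^{\frac12}X^*\Psi}^2\bigr)=(X,\cL X).
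\end{align*}
By \eqref{eq:eom}, $zG(X,Y)-(X,Y)=G(\cL X,Y)=G(X,\cL Y)$. So for $|z|\leq R$ the spectral theorem gives
\begin{align}
|G(X,Y)|&\leq(\im z)^{-1}\norm X_{(0)}\norm Y_{(0)},\label{eq:G0}\\
|zG(X,Y)-(X,Y)|&\lesssim(\im z)^{-1}\norm X_{(i)}\norm Y_{(j)}\qquad(i,j\in\{0,1\},\ i+j\geq1).\label{eq:G1}
\end{align}
Finally, for continuous $g$ with compact support in $(0,\infty)$, the definition of $\chi$ gives
\begin{align}\label{eq:Gchi}
\frac{(2\pi)^3}V\sum_qg(|q|)\,G(\rho_q,\rho_q)\longrightarrow\int g(|q|)\chi(q,z)\dd q
\end{align}
along the sequence of boxes that defines $\chi$.

\section{Proofs}\label{sec:proofs}

\subsection{Ground state estimates}

Let $c_p=a_p$ for $|p|>1$ and $c_p=a_p^*$ for $|p|\leq1$, and put $c(\xi)=V^{-1/2}\sum_p\xi(p)c_p$. These operators anticommute with each other and annihilate $\Psi_0$. With $d(p)=\bigl||p|^2-1\bigr|/2$, define
\begin{align*}
\cN=V^{-1}\sum_p|n_p-\theta(p)|,\qquad\tau=V^{-1}\sum_pd(p)|n_p-\theta(p)|=V^{-1}\bigl(\inner T-\inner T_0\bigr).
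\end{align*}
The vectors $c_p\Psi$ are mutually orthogonal, so
\begin{align}\label{eq:one}
\norm{c(\xi)\Psi}^2=V^{-1}\sum_p|\xi(p)|^2|n_p-\theta(p)|\leq\cN\norm\xi_\infty^2 .
\end{align}
The variational principle reads
\begin{align}\label{eq:var}
V\tau+\lambda\bigl(\inner W-\inner W_0\bigr)\leq0 .
\end{align}
Since $\inner W_0\leq0$ and $W^{\rm l},W^{\rm s}\geq0$, it implies that for every $\lambda>0$
\begin{align}\label{eq:crude}
\tau\lesssim\lambda,\qquad V^{-1}\sum_{k\neq0}v^{\rm l}(k)S_k\lesssim1 .
\end{align}
Unless we say that $\lambda$ is arbitrary, we now assume $\lambda\leq\frac12$ and $L\geq1/\lambda$, and we put $\epsilon=\lambda+\sqrt\tau$. By \eqref{eq:one}, one annihilator gains a factor $\sqrt\cN$. The next lemma shows that two annihilators gain almost its square.

\begin{lemma}[Pair estimates]\label{lem:pair} We have $\cN\lesssim\epsilon$, and:
\begin{enumerate}[label=(\roman*)]
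\item $\norm{c(\xi)c(\eta)\Psi}\lesssim\epsilon\sqrt\ell\,|\xi|_*\norm\eta_\infty$.
\item Let $C$ be a local polynomial of degree one with kernel $\sk$. For $k\neq0$ there is a decomposition $C_k=C_k^\downarrow+C_k^\uparrow$ into one-body operators with transfer $k$ and symbols bounded by $\norm\sk_\infty$, such that $C_k^\downarrow\Psi_0=C_k^{\uparrow*}\Psi_0=0$ and
\begin{align*}
V^{-2}\sum_{k\neq0}\bigl(\norm{C_k^\downarrow\Psi}^2+\norm{C_k^{\uparrow*}\Psi}^2\bigr)\lesssim\epsilon^2\ell\,\norm\sk_{C^m}^2 .
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\delta\geq\lambda$, the number of momenta with $d(p)\leq\delta$ is $\lesssim V(\delta+\delta^{3/2})$. Hence $\cN\lesssim\epsilon+\tau/\epsilon\lesssim\epsilon$. Let $\xi_t=e^{-td}\xi$. The same count and \eqref{eq:one} give
\begin{align}\label{eq:heat}
\norm{\xi_t}_2\lesssim t^{-\frac12}\norm\xi_\infty\quad(1\leq t\leq1/\lambda),\qquad
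\norm{c(\xi-\xi_1)\Psi}^2+\int_0^\infty\norm{c(d\xi_t)\Psi}^2\dd t\leq2\tau\norm\xi_\infty^2 .
\end{align}
For (i), write
\begin{align*}
c(\xi)c(\eta)={}&c(\xi)c(\eta-\eta_1)-c(\eta_1)c(\xi-\xi_1)+c(\xi_{1/\lambda})c(\eta_{1/\lambda})\\
&+\int_1^{1/\lambda}\bigl[c(\xi_t)c(d\eta_t)-c(\eta_t)c(d\xi_t)\bigr]\dd t .
\end{align*}
The third term has norm $\lesssim\lambda\norm\xi_\infty\norm\eta_\infty$. In the other terms, bound the left factor in norm and apply the right factor to $\Psi$. Then \eqref{eq:heat} and the Cauchy-Schwarz inequality in $t$ prove (i).

For (ii), it suffices to treat $C=a^*(\xi)a(\eta)$ with $|\xi|_*,|\eta|_*\lesssim1$. The operator $C-\inner C_0$ is a sum of terms of the types $cc$, $c^*c^*$ and $c^*c$. Put those of type $cc$ into $C^\downarrow$ and those of type $c^*c^*$ into $C^\uparrow$. Split each term $c(\xi)^*c(\eta)$ of the third type as
\begin{align*}
\Bigl[\tfrac12c(\xi_{1/\lambda})^*c(\eta_{1/\lambda})+\int_0^{1/\lambda}\!\!c(\xi_t)^*c(d\eta_t)\dd t\Bigr]
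+\Bigl[\tfrac12c(\xi_{1/\lambda})^*c(\eta_{1/\lambda})+\int_0^{1/\lambda}\!\!c(d\xi_t)^*c(\eta_t)\dd t\Bigr],
\end{align*}
and put the first bracket into $C^\downarrow$ and the second into $C^\uparrow$. This multiplies the coefficient of $a_p^*a_{p'}$ by a number in $[0,1]$ that depends only on $p$ and $p'$. By (i) and \eqref{eq:heat}, $\norm{C^\downarrow\Psi}+\norm{C^{\uparrow*}\Psi}\lesssim\epsilon\sqrt\ell$. Decomposing by momentum transfer as in \eqref{eq:parseval} gives (ii).
\end{proof}

\begin{lemma}[Comparison with the Fermi sea]\label{lem:wick}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $M=a^*(\xi_1)a^*(\xi_2)a(\xi_3)a(\xi_4)$, then
\begin{align*}
|\inner M-\inner M_0|\lesssim\epsilon\sqrt\ell\,\norm{\xi_1}_\infty|\xi_2|_*|\xi_3|_*\norm{\xi_4}_\infty .
\end{align*}
\item Let $\lambda$ be arbitrary. Let $M$ be a product of operators $a^\#(\xi_i)$, with the $\xi_i$ bounded and supported in a fixed ball, and of at most one block $a_y^*a_y$ or $a_y^*a^\#(\eta)a_y$. Then $|\inner M-\inner M_0|\lesssim\sqrt\cN\,|\eta|_*$, where the last factor is omitted if $\eta$ is absent.
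\end{enumerate}
\end{lemma}

\begin{proof}
Express $M$ through the operators $c,c^*$ and normal order it. All contractions are bounded, because each is a sum over a bounded set of momenta. The fully contracted term is $\inner M_0$. In every other term, at most one creator and at most one annihilator have a norm that is not controlled. They come from the parts of $\xi_1$ and $\xi_4$, or of $a_y^*$ and $a_y$, outside the unit ball. We anticommute them to the far left and the far right.

Each term now begins with a creator or ends with an annihilator, and \eqref{eq:one} proves (ii). In case (i), a term with both a creator and an annihilator is $O(\cN)$, by using \eqref{eq:one} on both sides. Any other term has at least two annihilators or at least two creators, and Lemma~\ref{lem:pair}(i) applies.
\end{proof}

The next estimate is in the spirit of the correlation inequalities of \cite{Bach,GS}. We need a smaller error than they provide.

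\begin{proposition}[Excess kinetic energy]\label{prop:energy} We have $\epsilon\lesssim\lambda\ell$, and hence $\tau\lesssim\lambda^2\ell^2$. Moreover,
\begin{align}\label{eq:Sk}
V^{-1}\sum_{0<|k|\leq R}v(k)\,|S_k-S_k^0|\lesssim\lambda\ell^2 .
\end{align}
\end{proposition}

\begin{proof}
Choose $\Phi$ with $\widehat\Phi>0$ on $\{|k|\leq R\}$. We bound both parts of $W$ from below.

\emph{Short range.} On the two-particle space let $\Pi=(1-\theta)\otimes(1-\theta)$, where $\theta$ now denotes the projection on the Fermi ball. Write
\begin{align*}
w=\Pi w\Pi+(1-\Pi)w+\Pi w(1-\Pi),\qquad1-\Pi=\theta\otimes1+(1-\theta)\otimes\theta .
\end{align*}
The first term is non-negative, and its expectation in $\Psi_0$ vanishes. In each of the other terms, $w$ stands next to a projection $\theta$ acting on one of the two particles. Let $y$ be the position of the other particle. If $\zeta\in C_c^\infty$ is real and equals one on the unit ball, then $\theta w_y=\int|\theta\zeta^x\rangle\langle w_y\zeta^x|\dd x$. So the second quantization of these terms is an integral over $x$ and $y$ of monomials as in Lemma~\ref{lem:wick}(i), with $|\xi_2|_*|\xi_3|_*\lesssim|w_y\zeta^x|_*$. By \eqref{eq:wsum},
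\begin{align}\label{eq:short}
\inner{W^{\rm s}}\geq\inner{W^{\rm s}}_0-CV\epsilon\sqrt\ell .
\end{align}

\emph{Long range.} Let $b_k=\sum a_p^*a_{p+k}$, summed over $|p|\leq1<|p+k|$, and let $\gamma_k^2=V^{-1}\norm{b_k\Psi}^2$. Both $[b_k,b_k^*]$ and $[b_k,\rho_k]$ equal $\sum(a_p^*a_p-a_{p+k}^*a_{p+k})$, summed over the same set. Therefore
\begin{align*}
V^{-1}\norm{b_k^*\Psi}^2\leq S_k^0+\gamma_k^2,\qquad
S_k^0-\cN\leq V^{-1}\inner{[b_k,\rho_k]}\leq\sqrt{S_k}\Bigl(\sqrt{S_k^0}+2\gamma_k\Bigr).
\end{align*}
It follows that $\sqrt{S_k}\geq\sqrt{S_k^0}-2\gamma_k-\cN/\sqrt{S_k^0}$, and so
\begin{align*}
(S_k^0-S_k)_+\leq4\gamma_k\sqrt{S_k^0}+2\cN .
\end{align*}
The operator $V^{-1}\sum_kb_k$ is a spin sum of terms $c(\theta)c(1-\theta)$, so Lemma~\ref{lem:pair}(i) gives $V^{-1}\sum_k\gamma_k^2\lesssim\epsilon^2\ell$. We use the last display for $|k|\geq\lambda$, together with $V^{-1}\sum_{|k|\geq\lambda}v^{\rm l}(k)^2S_k^0\lesssim\ell$. For $|k|<\lambda$ we use $(S_k^0-S_k)_+\leq S_k^0\lesssim|k|$. This yields
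\begin{align}\label{eq:long}
V^{-1}\sum_{k\neq0}v^{\rm l}(k)(S_k^0-S_k)_+\lesssim\epsilon\ell .
\end{align}

Inserting \eqref{eq:short} and \eqref{eq:long} into \eqref{eq:var}, we obtain
\begin{align*}
\tau+\frac\lambda{2V}\sum_{k\neq0}v^{\rm l}(k)(S_k-S_k^0)_+\lesssim\lambda\epsilon\ell .
\end{align*}
Hence $\epsilon^2\lesssim\lambda\epsilon\ell$, and both claims follow.
\end{proof}

\subsection{Commutators with the interaction}

\begin{lemma}[Local commutators]\label{lem:local} Let $O$ be a local polynomial with kernel $\sk$.
\begin{enumerate}[label=(\roman*)]
\item For arbitrary $\lambda>0$, $\norm{[W,O]\Psi}\lesssim\norm\sk_{C^m}$. The constant depends only on the degree and on the diameter of $\supp\sk$.
\item If $X$ is a local polynomial or the identity, then
\begin{align*}
\lim_{\lambda\to0}\limsup_{L\to\infty}\bigl|\inner{X[W,O]}-\inner{X[W,O]}_0\bigr|=0 .
\end{align*}
This is uniform in the choice of $\Psi$, and in kernels that are bounded in $C^m$ and supported in a fixed ball.
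\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Long range.} We have
\begin{align}\label{eq:WlO}
[W^{\rm l},O]=\frac1V\sum_{k\neq0}v^{\rm l}(k)[\rho_k,O]\rho_k^*+\frac1{2V}\sum_{k\neq0}v^{\rm l}(k)[\rho_k^*,[\rho_k,O]].
\end{align}
Both commutators are local polynomials. The kernel of $[\rho_k,O]$ depends smoothly on $k\in\R^3$ and vanishes at $k=0$. By a Fourier expansion in $k$, on $\supp v^{\rm l}$ we can write $[\rho_k,O]=\sum_ye^{ik\cdot y}\,k\cdot O_y$, where the $O_y$ are vectors of local polynomials and $\sum_y\norm{O_y}\lesssim\norm\sk_{C^m}$. The first sum in \eqref{eq:WlO} is then $\sum_yO_y\cdot E_y$, where
\begin{align*}
E_y=V^{-1}\sum_{k\neq0}v^{\rm l}(k)\,k\,e^{ik\cdot y}\rho_k^*,\qquad\norm{E_y\Psi}^2=V^{-1}\sum_{k\neq0}v^{\rm l}(k)^2|k|^2S_k .
\end{align*}
Consequently,
\begin{align}\label{eq:Wlbound}
\norm{[W^{\rm l},O]\Psi}\lesssim\norm\sk_{C^m}\Bigl[\Bigl(V^{-1}\sum_{k\neq0}v^{\rm l}(k)S_k\Bigr)^{\frac12}+V^{-1}\sum_{k\neq0}v^{\rm l}(k)\Bigr],
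\end{align}
and the bracket is bounded by \eqref{eq:crude}.

\emph{Short range.} Partition the torus into cubes $B$ of side between $1$ and $2$, and let $N_B$ count the particles in $B$. The indicator function of $B$ is bounded by a finite combination of translates of $\Phi$, and $\widehat\Phi^2\lesssim v^{\rm l}$. So \eqref{eq:crude} gives
\begin{align}\label{eq:NB}
\norm{N_B\Psi}\lesssim1 .
\end{align}
By \eqref{eq:Wsa}, $[W^{\rm s},a^\#(\xi)]$ is, up to sign, the sum over pairs of cubes of
\begin{align*}
J=\int_{B'}a_y^*\,a^\#(1_Bw_y\xi)\,a_y\dd y .
\end{align*}
Let $N'$ count the particles in $B\cup B'$, and let $\sigma=\sup_{y\in B'}\norm{1_Bw_y\xi}_2$. The Cauchy-Schwarz inequality gives $|\inner{\psi',J\psi}|\leq\sigma\norm{\sqrt{N'}\psi'}\norm{\sqrt{N'}\psi}$. Since $J$ changes $N'$ by exactly one, it follows that $\norm{J\psi}\leq\sigma\norm{(N'+1)\psi}$. For $\xi=\zeta^x$ with $\zeta\in C_c^\infty$, the numbers $\sigma$ have a bounded sum over $B$ and $B'$. Also, $\norm{N'a^\#(\eta)\psi}\leq\norm\eta_2(\norm{N'\psi}+\norm\psi)$. The Leibniz rule and \eqref{eq:NB} now give $\norm{[W^{\rm s},O]\Psi}\lesssim\norm\sk_{C^m}$. Only the moduli of the functions $\zeta^x$ in position space have entered, so the location of $\supp\sk$ is irrelevant. This proves (i).

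For (ii), choose $\Phi$ with $\widehat\Phi$ supported in $\{|k|\leq\kappa\}$, where $\kappa\leq1$. By \eqref{eq:Wlbound} and \eqref{eq:Sk}, the contribution of $W^{\rm l}$ to either expectation is $O(\kappa+\sqrt\lambda\,\ell)$, uniformly in $\kappa$. By \eqref{eq:Wsa}, \eqref{eq:wsum} and Lemma~\ref{lem:wick}(ii), the contribution of $W^{\rm s}$ to the difference is at most $C_\kappa\sqrt\cN$. Let $\lambda\to0$ and then $\kappa\to0$.
\end{proof}

\begin{proposition}[Double commutators]\label{prop:double}
Let $0<|q|\leq R$, and let $\alpha,\beta$ be smooth functions that are constant outside the ball of radius $R+3$. Put $A=\rho_q[\alpha]$ and $B=\rho_q[\bar\beta]$. Then
\begin{align}\label{eq:double}
\bigl|(B,[W,A])-(B,[W,A])_0\bigr|\lesssim\lambda\ell^{\frac32}\norm\alpha_{C^m}\norm\beta_{C^m},
\end{align}
and, with the spin sums carried out,
\begin{align}\label{eq:HF}
(B,[W,A])_0={}&v(q)\Bigl(\frac2V\sum_pD_p\alpha_p\Bigr)\Bigl(\frac2V\sum_pD_p\beta_p\Bigr)\nonumber\\
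&+\frac1{V^2}\sum_{p\neq p'}v(p-p')D_pD_{p'}(\alpha_p-\alpha_{p'})(\beta_p-\beta_{p'}).
\end{align}
\end{proposition}

\begin{proof}
The quantity $V(B,[W,A])_0$ is the mixed derivative at $s=t=0$ of the direct plus exchange energy of the one-particle operator $e^{sA}e^{-tB^*}\theta e^{tB^*}e^{-sA}$. Its first derivatives have matrix elements $\alpha_pD_p$ from $p$ to $p+q$, and $\beta_pD_p$ from $p+q$ to $p$. Its mixed derivative is $\sum_p\alpha_p\beta_pD_p(|p+q\rangle\langle p+q|-|p\rangle\langle p|)$. The direct energy gives the first term of \eqref{eq:HF}. The exchange energy gives $2V^{-2}\sum v(p-p')D_pD_{p'}\alpha_p(\beta_p-\beta_{p'})$, which is the second term after symmetrization.

We now prove \eqref{eq:double} with $\epsilon\sqrt\ell$ in place of $\lambda\ell^{3/2}$, for $\alpha$ and $\beta$ of norm one. Since $[W,\rho_q]=0$, we may subtract a constant from $\alpha$ and assume that it has compact support.

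\emph{Short range.} By \eqref{eq:rankone} and \eqref{eq:Wsa},
\begin{align*}
[W^{\rm s},A]=\iint e^{iq\cdot x}\,a_y^*\bigl[a^*(w_y\tilde\alpha^x)a(\zeta^x)-a^*(\tilde\alpha^x)a(w_y\zeta^x)\bigr]a_y\dd x\dd y .
\end{align*}
Commuting with $B^*$ shifts one of the four functions in momentum and multiplies it by a bounded function. This increases $\norm\cdot_\infty$ and $\norm\cdot_2$ by at most a constant factor. Lemma~\ref{lem:wick}(i) and \eqref{eq:wsum} give the required bound.

\emph{Long range.} With $X\circ Y=\frac12(XY+YX)$,
\begin{align*}
(B,[W^{\rm l},A])=\frac1{V^2}\sum_{k\neq0}v^{\rm l}(k)\Bigl\langle\rho_k^*\circ[B^*,[\rho_k,A]]+[\rho_k,B]^*\circ[\rho_k,A]\Bigr\rangle .
\end{align*}
The symbol of $[\rho_k,A]$ is $\alpha(p)-\alpha(p+k)$. So on $\supp v^{\rm l}$ we have
\begin{align*}
[\rho_k,A]=k\cdot C_{k+q},\qquad[\rho_k,B]=k\cdot C'_{k+q},\qquad[B^*,[\rho_k,A]]=k\cdot C''_k,
\end{align*}
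where $C,C',C''$ are vectors of local polynomials of degree one with controlled kernels.

Let $C$ now be any component of these, and let $X$ be a one-body operator with transfer $k\neq0$ and bounded symbol. With the decomposition of Lemma~\ref{lem:pair}(ii),
\begin{align*}
\inner{X^*\circ C_k}=\inner{X\Psi,C_k^\downarrow\Psi}+\inner{C_k^{\uparrow*}\Psi,X^*\Psi}+\inner{[X^*,C_k^\uparrow-\tfrac12C_k]}.
\end{align*}
The first two terms vanish when $\Psi$ is replaced by $\Psi_0$. The commutator in the third has transfer zero and a bounded symbol, so its expectations in $\Psi$ and $\Psi_0$ differ by $O(V\cN)$. Hence
\begin{align}\label{eq:XC}
V^{-1}\bigl|\inner{X^*\circ C_k}-\inner{X^*\circ C_k}_0\bigr|\lesssim\norm X_{(0)}\delta_k+\epsilon,\qquad\mbox{where}\quad V^{-1}\sum_{k\neq0}\delta_k^2\lesssim\epsilon^2\ell .
\end{align}
We sum \eqref{eq:XC} with the Cauchy-Schwarz inequality. For $X=\rho_k$ the weight is $v^{\rm l}(k)|k|$. Its Riemann sum is bounded, and $V^{-1}\sum_kv^{\rm l}(k)^2|k|^2S_k\lesssim1$ by \eqref{eq:crude}. For $X=C'_{k+q}$ the weight $v^{\rm l}(k)|k|^2$ is bounded with compact support, and $V^{-1}\sum_k\norm{C'_k}_{(0)}^2\lesssim1$ by \eqref{eq:parseval}. In both cases the sum is $O(\epsilon\sqrt\ell)$.

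This leaves the second product at $k=-q$, where both factors have transfer zero. They are bounded by $CV$, and they differ from their values in $\Psi_0$ by at most $C\sum_pc_p^*c_p$, with which they commute. This term therefore contributes $O(\cN)$. Proposition~\ref{prop:energy} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

In this subsection, constants may contain a fixed power of $1/\im z$. Let $\zeta\in C_c^\infty$ be real and radial, equal to one for $|p|\leq R+2$ and supported in $\{|p|\leq R+3\}$. For $0<|q|\leq R$, set
\begin{align*}
\rho^<=\rho_q[\zeta],\quad\rho^>=\rho_q[1-\zeta],\quad A=\rho_q[\zeta u],\quad A'=\rho_q[\zeta\bar u],\quad Y=[W,A],\quad Y'=[W,A'].
\end{align*}
Then $\rho^<=(z-\cL)A+\lambda Y=(\bar z-\cL)A'+\lambda Y'$. Repeated use of \eqref{eq:eom} gives the exact identity
\begin{align}\label{eq:expansion}
G(\rho_q,\rho_q)={}&(\rho_q,A)+\lambda(A',Y)+\lambda^2G(Y',Y)\nonumber\\
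&+(A',\rho^>)+G(\rho^>,\rho^>)+\lambda G(\rho^>,Y)+\lambda G(Y',\rho^>).
\end{align}

\emph{Step 1: the residuals.} After multiplication by a smooth cutoff in $q$, the operators $A$ are the components $O_q$ of a local polynomial of degree one. The same is true of $A'$ and of the adjoints. By \eqref{eq:parseval} and Lemma~\ref{lem:local}(i),
\begin{align}\label{eq:residual}
V^{-1}\sum_{0<|q|\leq R}\bigl(\norm Y_{(0)}^2+\norm{Y'}_{(0)}^2\bigr)\lesssim1 .
\end{align}

\emph{Step 2: large momenta.} For any two symbols, $(\rho_q[\bar\beta],\rho_q[\alpha])=V^{-1}\sum_p\alpha_p\beta_p(n_p-n_{p+q})$. On the support of $1-\zeta$ we have $|p|,|p+q|\geq2$. Therefore $(A',\rho^>)$, $(\rho^>,\rho^>)$ and $(\rho^>,[T,\rho^>])$ are all $O(\tau)$. The expression \eqref{eq:HF} vanishes if one of the symbols is $1-\zeta$. So Proposition~\ref{prop:double} shows that $(\rho^>,[W,\rho^>])$, $(\rho^>,Y)$ and $(Y',\rho^>)$ are $O(\lambda\ell^{3/2})$. In particular, $\norm{\rho^>}_{(1)}\lesssim\lambda\ell$. By \eqref{eq:G0} and \eqref{eq:G1}, the last five terms of \eqref{eq:expansion} are
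\begin{align*}
O\Bigl(\lambda^2\ell^2\bigl(1+\norm Y_{(0)}^2+\norm{Y'}_{(0)}^2\bigr)\Bigr).
\end{align*}

\emph{Step 3: the two main terms.} By Proposition~\ref{prop:double}, $\lambda(A',Y)=\lambda(A',Y)_0+O(\lambda^2\ell^{3/2})$. Formula \eqref{eq:HF} with $\alpha=\beta=\zeta u$ exhibits $(A',Y)_0$ as a Riemann sum for $v\chi_0^2+\chi_{\rm x}$. Likewise, $(\rho_q,A)_0$ is a Riemann sum for $\chi_0$.

Let $g$ be continuous with $|g|\leq1$ and compact support in $(0,R)$. Writing $\alpha^{(q)}=\zeta u$, we have
\begin{align*}
V^{-1}\sum_qg(|q|)\bigl[(\rho_q,A)-(\rho_q,A)_0\bigr]=V^{-1}\sum_p\bigl(n_p-\theta(p)\bigr)\varphi_L(p),
\end{align*}
where $\varphi_L(p)=V^{-1}\sum_qg(|q|)\bigl[\alpha^{(q)}(p)-\alpha^{(q)}(p-q)\bigr]$. As $L\to\infty$, $\varphi_L$ converges uniformly to a \emph{radial} function $\varphi$, whose Lipschitz constant is bounded independently of $g$. Since $\sum_p(n_p-\theta(p))=0$, we may subtract from $\varphi$ its value on the unit sphere. What remains is $O(d(p))$. The right-hand side is therefore $O(\tau)+o(1)$ as $L\to\infty$.

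Combining the three steps with \eqref{eq:Gchi} and $\tau\lesssim\lambda^2\ell^2$, we find
\begin{align*}
\Bigl|\int g(|q|)\bigl(\chi-\chi_0-\lambda v\chi_0^2-\lambda\chi_{\rm x}\bigr)\dd q\Bigr|\lesssim\lambda^2\ell^2 .
\end{align*}
The function in parentheses is radial, so the supremum over $g$ gives \eqref{eq:main}. The statement on $F=(\chi-\chi_0)/(\chi\chi_0)$ follows because $\chi_0\neq0$. \qed

\subsection{Proof of Proposition~\ref{prop:fx} and Corollary~\ref{cor:error}}

\begin{proof}[Proof of Proposition~\ref{prop:fx}]
Let $\hat q=q/|q|$ and $\Sigma=(2\pi)^{-3}v*\theta$. The function $\Sigma$ is continuous, radial and strictly decreasing in $|p|$. Expanding the square in \eqref{eq:chi0chix} gives
\begin{align*}
\chi_{\rm x}=2\int D_pu_p^2\bigl(\Sigma(p)-\Sigma(p+q)\bigr)\frac{\mathrm dp}{(2\pi)^3}-2\iint v(p-p')D_pu_pD_{p'}u_{p'}\frac{\mathrm dp\dd p'}{(2\pi)^6}.
\end{align*}
Let $z$ decrease to $\omega_+$ along the real axis. Then $D_pu_p$ stays bounded away from $p=\hat q$. Near that point, $D_p=\theta(p)$ and $u_p$ increases to $|q|^{-1}(1-p\cdot\hat q)^{-1}$. On the unit ball, this function lies in $L^{3/2}$ but not in $L^2$. So $\chi_0$ stays bounded, and so does the second integral, by the Hardy-Littlewood-Sobolev inequality. The first integral tends to $+\infty$, because $\Sigma(\hat q)>\Sigma(\hat q+q)$. Hence $\chi_{\rm x}$ is not a constant multiple of $\chi_0^2$.

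Next let $z=|q|s$ and $q\to0$ in a fixed direction. The measures $|q|^{-1}D_p\dd p$ converge to $\mu=p\cdot\hat q$ times the surface measure of the unit sphere. We have $u_p-u_{p'}=u_pu_{p'}\,q\cdot(p-p')$, and the azimuthal average of $|p-p'|^{-2}$ on the sphere is $(2|\mu-\mu'|)^{-1}$. With $\phi(\mu)=\mu/(s-\mu)^2$, this gives $\mathfrak f=\frac\pi2\,\mathcal I/\mathcal J^2$, where
\begin{align*}
\mathcal J=\int_{-1}^1\frac{\mu\dd\mu}{s-\mu},\qquad
\mathcal I=\int_{-1}^1\int_{-1}^1|\mu-\mu'|\phi(\mu)\phi(\mu')\dd\mu\dd\mu'=2\int_{-1}^1\Bigl(\int_{-1}^t\phi\Bigr)\Bigl(\int_t^1\phi\Bigr)\mathrm dt .
\end{align*}
As $s\to i\infty$, we have $s^2\mathcal J\to\frac23$ and $s^4\mathcal I\to-\frac12\int_{-1}^1(1-t^2)^2\dd t=-\frac8{15}$. So $\mathfrak f\to-3\pi/5$. As $s\to0$ along the imaginary axis, $\mathcal J\to-2$, $\int_{-1}^1\phi\to i\pi$, and
\begin{align*}
\int_{-1}^t\phi=\frac s{s-t}-\frac s{s+1}+\log\frac{s-t}{s+1}\longrightarrow\log|t|+i\pi1_{t>0}.
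\end{align*}
The convergence is dominated by $C+|\log|t||$. Hence $\mathcal I\to-8$ and $\mathfrak f\to-\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:error}]
On $\mathcal Q\times I$, the functions $\chi_0$, $\chi_0^{-1}$ and $f_{\rm x}$ are bounded. By Theorem~\ref{thm:main}, we may replace $\chi$ by $\tilde\chi=\chi_0+\lambda\chi_0^2(v+f_{\rm x})$ at a cost $O(\lambda^2\ell^2)$. If $F=O(\lambda)$, then $\chi_F=\chi_0+F\chi_0^2+O(\lambda^2)$. This proves (i) and (iii). It also proves the upper bound in (ii), by choosing a bounded measurable minimizer $f(q)$.

For the lower bound, fix $q$ and suppose that $\int_I|\tilde\chi-\chi_F|\,|\mathrm dz|=O(\lambda)$ along some sequence $\lambda\to0$. Then $\chi_F-\chi_0=O(\lambda)$ at some point of $I$, so $F(q)=\chi_0^{-1}-\chi_F^{-1}=O(\lambda)$ and the expansion above applies. This gives the lower bound for each $q$, and Fatou's lemma gives it for the integral. The minimum is positive for each $q$, since $f_{\rm x}(q,\cdot)$ is holomorphic and not constant.
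\end{proof}

\subsection{Proof of Theorem~\ref{thm:doubles}}

\emph{Upper bound.} It suffices to bound $\int h(|q|)g(\omega)(2\omega)^{-1}\dd\nu$ for smooth $h,g\geq0$ whose supports form a rectangle above the continuum. Let $\tilde g$ be an almost analytic extension of $g$ supported in a thin complex neighborhood of $\supp g$, so that $\bar\partial\tilde g=O(|\im z|^m)$. The functions $\chi_0$ and $\chi_{\rm x}$ are holomorphic in this neighborhood, and $\chi(q,\bar z)=\overline{\chi(q,z)}$ defines $\chi$ below the real axis. By the Cauchy-Pompeiu formula,
\begin{align*}
\int\frac{h(|q|)g(\omega)}{2\omega}\dd\nu=-\frac1\pi\int_\C\bar\partial\tilde g(z)\int h(|q|)\bigl(\chi-\chi_0-\lambda v\chi_0^2-\lambda\chi_{\rm x}\bigr)\dd q\dd^2z .
\end{align*}
The bound now follows from \eqref{eq:main}.

\emph{Lower bound, Step 1: a test operator.} Choose $(|q_0|,\omega_0)\in U$, a unit vector $e\perp q_0$, and $s\in(0,1)$ with $\omega_0+s^2>1$. Put $r=(\omega_0+s^2-|q_0|^2/4)^{1/2}$, and consider the momenta
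\begin{align}\label{eq:config}
h_{1,2}=\pm se,\qquad p_{1,2}=\tfrac12q_0\pm re .
\end{align}
Then $|h_i|<1<|p_i|$. Moving two electrons from $h_1,h_2$ to $p_1,p_2$ transfers the momentum $q_0$ and the kinetic energy $\omega_0$. Moreover, at $q=q_0$,
\begin{align}\label{eq:deltas}
\Delta_{h_i}=\tfrac12|q_0|^2<\omega_0,\qquad\Delta_{p_i-q_0}=0 .
\end{align}
Choose smooth functions $f(q)$ and $g(\omega)$ with values in $[0,1]$, equal to one near $q_0$ and $\omega_0$, and with very small supports. Let $\sk\geq0$ be a non-zero smooth function supported in a still smaller neighborhood of \eqref{eq:config}. Define
\begin{align*}
O=V^{-2}\sum\sk\;a_{p_1\uparrow}^*a_{p_2\downarrow}^*a_{h_2\downarrow}a_{h_1\uparrow},\qquad\rho_f=V^{-1}\sum_qf(q)\rho_q,\qquad M=\inner{\rho_f\Psi,g(K)O\Psi}.
\end{align*}
Since $|M|\leq\norm O\norm{g(K)\rho_f\Psi}$, we have $\limsup_L|M|^2\lesssim\nu(U)$ along the sequence defining $\nu$. It remains to show that $|M|\geq c\lambda$ for small $\lambda$ and large $L$.

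\emph{Step 2: reduction to the Fermi sea.} Write $g(\omega)=\int\check g(t)e^{it\omega}\dd t$ and $O_t=e^{itT}Oe^{-itT}$. Then $\int\check g(t)O_t\dd t=O$. As $g(-K)=0$,
\begin{align*}
M=\int\check g(t)\inner{[\rho_f^*,e^{itH}Oe^{-itH}]}\dd t .
\end{align*}
By \eqref{eq:deltas}, every term of the local polynomial $[\rho_f^*,O]$ changes the kinetic energy by an amount close to $\omega_0$ or to $\omega_0-|q_0|^2/2$. Dividing the kernel by this amount, we get a local polynomial $O'$ with $[\rho_f^*,O]=[T,O']$. Since $\inner{[H,O']}=0$, Duhamel's formula gives the exact identity
\begin{align}\label{eq:M}
\frac M\lambda=-\inner{[W,O']}+i\int\check g(t)\int_0^t\Bigl\{&\inner{e^{-i(t-t')K}\rho_f\Psi,[W,O_{t'}]\Psi}\nonumber\\
&-\inner{[W,O_{t'}]^*\Psi,e^{-i(t-t')K}\rho_f^*\Psi}\Bigr\}\dd t'\dd t .
\end{align}
Let $M_L$ be the right-hand side with $\Psi$ and $K$ replaced by $\Psi_0$ and $K_0=T-\inner T_0$. We claim that $M/\lambda-M_L\to0$ when first $L\to\infty$ and then $\lambda\to0$.

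Let $X=V^{-1}\sum_qf(q)\rho_q[\zeta]$, with $\zeta$ as in the proof of Theorem~\ref{thm:main} and $R$ large. Then $X\Psi_0=\rho_f\Psi_0$. In the stated limit, $\inner{\rho_f^*\rho_f}$ approaches its value in $\Psi_0$ by \eqref{eq:Sk}, and so do $\inner{\rho_f^*X}$ and $\inner{X^*X}$ by Lemma~\ref{lem:wick}(ii). Hence $\norm{(\rho_f-X)\Psi}\to0$. By Duhamel's formula and Lemma~\ref{lem:local}(i), $\norm{e^{itK}\rho_f\Psi-X_t\Psi}\to0$ for each $t$, where $X_t=e^{itT}Xe^{-itT}$. The same holds for $\rho_f^*$. Lemma~\ref{lem:local}(ii) now applies to each term of \eqref{eq:M}. By Lemma~\ref{lem:local}(i), the integrand in braces grows at most polynomially in $t$. The claim follows by dominated convergence.

\emph{Step 3: evaluation of $M_L$.} At fixed $L$, $\Psi_0$ is the non-degenerate ground state of $T$. So $\Psi=\Psi_0+O(\lambda)$ for a suitable phase, and \eqref{eq:M} shows that $M_L$ is the limit of $M/\lambda$ as $\lambda\to0$ at fixed $L$. We compute this limit for a single monomial $Z=a_{p_1\uparrow}^*a_{p_2\downarrow}^*a_{h_2\downarrow}a_{h_1\uparrow}$ of $O$, with momentum transfer $q$ and energy transfer $\omega$.

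Let $\Xi$ consist of the momenta $h_i$, $p_i-q$ and all $p$ with $D_p\neq0$. Let $u_p=(\omega-\Delta_p)^{-1}$ on $\Xi$ and $u_p=0$ elsewhere, and put $A=\rho_q[u]$ and $\rho'=\rho_q[1-1_\Xi]$. Then
\begin{align*}
\rho_q=(\omega-\cL)A+\rho'+\lambda[W,A].
\end{align*}
The first term contributes $-\lambda\inner{g(K)A\Psi,[W,Z]\Psi}$ to $\inner{\rho_q\Psi,g(K)Z\Psi}$. This is $o(\lambda)$, because $g(K_0)A\Psi_0=0$. For the second term, $\rho'\Psi=O(\lambda)$ and $g(K)Z\Psi\to Z\Psi_0$, while $\rho'^*Z\Psi_0=0$. So it also contributes $o(\lambda)$. The third term contributes $\lambda V^{-1}\mathcal A+o(\lambda)$, where
\begin{align*}
\mathcal A=v(p_2-h_2)\bigl(u_{h_1}-u_{p_1-q}\bigr)+v(p_1-h_1)\bigl(u_{h_2}-u_{p_2-q}\bigr).
\end{align*}
There is no exchange term, as the two spins are opposite. This is the two-pair amplitude of formal perturbation theory \cite{GL}. By \eqref{eq:deltas}, $\mathcal A$ is strictly positive at \eqref{eq:config}, and hence on $\supp\sk$. Thus
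\begin{align*}
M_L=V^{-4}\sum\sk\,\mathcal A\longrightarrow(2\pi)^{-12}\int\sk\,\mathcal A>0,
\end{align*}
which completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:never}}

Here $\lambda>0$ is fixed, and constants may depend on it. The proof follows the physical idea that scattering at large momentum transfer measures the momentum distribution \cite{PT}. Pass to a subsequence of boxes along which the measures $V^{-1}\sum_pn_p\delta_p$ converge. The limit has a bounded density. By \eqref{eq:crude} the kinetic energy per volume is bounded, so no mass escapes to infinity.

\emph{Step 1: the limit has mass outside the unit ball.} Otherwise $\cN\to0$. Let $O$ be as in the preceding proof, but with $\sk\geq0$ supported near $(p_1,p_2,h_1,h_2)=(P,-P,0,0)$ and positive at this point. Take $|P|$ much larger than $1$ and than the radius of $\supp v^{\rm l}$. Then $[T,O]$, as well as the polynomials $O_y$ and the double commutators arising in \eqref{eq:WlO}, create only particles outside the unit ball. By \eqref{eq:one}, $\inner{[T,O]}$ and $\inner{[W^{\rm l},O]}$ tend to zero, and they vanish in $\Psi_0$. By Lemma~\ref{lem:wick}(ii), $\inner{[W^{\rm s},O]}-\inner{[W^{\rm s},O]}_0\to0$. Hence
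\begin{align*}
0=\inner{[H,O]}=\lambda\inner{[W,O]}_0+o(1)=\lambda V^{-3}\sum_{p_1+p_2=h_1+h_2}\sk\,v(p_1-h_1)+o(1).
\end{align*}
The right-hand side has a positive limit, which is a contradiction.

Since the limit has a density, we can therefore find a unit vector $e$, functions $0\leq g_i\leq1$ in $C_c^\infty((1,\infty))$ with disjoint supports, and functions $0\leq\alpha_i\in C_c^\infty(\R^3)$, for $i=1,2$, such that
\begin{align*}
\lim_LV^{-1}\sum_p\alpha_i(p)n_p>0,\qquad g_i=1\mbox{ near }\{p\cdot e:p\in\supp\alpha_i\}.
\end{align*}

\emph{Step 2: two windows of absorption.} Let $\kappa$ be large, let $|q-\kappa e|\leq1$, and fix $i$. Put $A_q=\rho_q[\alpha_i]$ and $P_q=g_i\bigl((K-|q|^2/2)/\kappa\bigr)$. The density of particles with momentum at least $\kappa/2$ is $O(\kappa^{-2})$. So for large $L$ we have $(\rho_q,A_q)\geq c>0$, with $c$ independent of $\kappa$. With sums over $|q-\kappa e|\leq1$, we also have
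\begin{align}\label{eq:bounds}
V^{-2}\sum_q\bigl(\norm{\rho_q\Psi}^2+\norm{A_q\Psi}^2\bigr)\lesssim1,\qquad V^{-2}\sum_q\bigl(\norm{A_q^*\Psi}^2+\norm{(1-P_q)A_q\Psi}^2\bigr)\lesssim\kappa^{-2}.
\end{align}
Indeed, all four bounds follow from \eqref{eq:parseval} after inserting a smooth cutoff in $q-\kappa e$. For $\rho_q$, the resulting operator is multiplication by $\sum_je^{i\kappa e\cdot x_j}f(x_j)$ with a fixed rapidly decaying $f$, and we use \eqref{eq:NB}. For $A_q$, it is a bounded local polynomial. For $A_q^*$, we use \eqref{eq:one}. For the last term, note that $g_i(p\cdot q/\kappa)=1$ on $\supp\alpha_i$. Duhamel's formula then gives
\begin{align*}
(P_q-1)A_q\Psi=\frac{i\lambda}\kappa\int\check g_i(t)\int_0^te^{i(t-t')(K-|q|^2/2)/\kappa}\,\bigl[W,\rho_q[\alpha_ie^{it'p\cdot q/\kappa}]\bigr]\Psi\dd t'\dd t,
\end{align*}
and Lemma~\ref{lem:local}(i) applies uniformly in $\kappa$.

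Now write
\begin{align*}
V(\rho_q,A_q)=\inner{P_q\rho_q\Psi,A_q\Psi}+\inner{\rho_q\Psi,(1-P_q)A_q\Psi}-\inner{A_q^*\Psi,\rho_q^*\Psi}.
\end{align*}
Multiply by a continuous, compactly supported function $0\leq h(|q|)\leq1$, sum over $q$, and let $L\to\infty$. By \eqref{eq:bounds} and the Cauchy-Schwarz inequality,
\begin{align}\label{eq:windows}
c\int_{|q-\kappa e|\leq1}h(|q|)\dd q\lesssim\Bigl(\int h(|q|)\,g_i\Bigl(\frac{\omega-|q|^2/2}\kappa\Bigr)^2\frac{\mathrm d\nu}{\omega}\Bigr)^{\frac12}+\frac1\kappa .
\end{align}
Let $\mathcal E_i$ be the set of $q$ with $\bigl||q|-\kappa\bigr|\leq1$ for which $\nu_q$ gives no mass to the window $\{\omega:g_i((\omega-|q|^2/2)/\kappa)>0\}$. This set is radial, and the masses of the $\nu_q$ are locally bounded. So we may let $h$ approach the indicator function of $\mathcal E_i$ in \eqref{eq:windows}. We conclude that $\mathcal E_i$ covers a part of the ball $\{|q-\kappa e|\leq1\}$ of measure $O(1/\kappa)$.

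For large $\kappa$ there is thus a set of $q$ of positive measure for which $\nu_q$ has mass in both windows. The windows are disjoint and lie above $\omega_+(q)$. If the Dyson equation held at such a $q$ with $F(q)$ independent of $z$, then $F(q)$ would be real, as one sees by taking $z$ imaginary. The restriction of $\nu_q$ to $(\omega_+,\infty)$ would then consist of at most one atom. This is a contradiction. \qed

\end{document}
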